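\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb, amsthm, enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{clm}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathcal Z}
\newcommand{\A}{\mathcal A}

\begin{document}

\title{On the zone of a convex surface in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Z$ be the zone of the boundary of a convex set in an arrangement of $n\ge 2d$ hyperplanes in $\R^d$. Raz \cite{Raz} bounded the complexity of the outer part of $\Z$ by $O(dn^{d-1})$. We prove that the entire zone, including its inner part, has complexity at most $d^{O(\log d)}\,3^d\binom{n}{d-1}$, and that it has at most $d^{O(\log d)}\binom{n}{d-1}$ distinct vertices. For all $d$ and $n\ge 2d$, both bounds are tight up to the factor $d^{O(\log d)}$, already for the outer part of the zone of a halfspace.
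\end{abstract}

\section{Introduction}

A set $H$ of $n$ hyperplanes partitions $\R^d$ into relatively open convex faces, which form the \emph{arrangement} $\A(H)$. The faces of dimension $0$, $1$ and $d$ are its \emph{vertices}, \emph{edges} and \emph{cells}. The \emph{zone} of a set $\sigma$ consists of the cells that meet $\sigma$. Its \emph{complexity} is the number of pairs formed by a cell of the zone and a face on the boundary of that cell. We study the case where $\sigma$ bounds a convex set $K$, and we ask how the complexity depends on both $n$ and $d$.

\paragraph{Planar arrangements.}
The zone of a line has linear complexity, and the best constant is known \cite{BEPY}. For a convex curve, Davenport--Schinzel sequences give $O(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function \cite{EGP}. This bound is tight for pseudolines, so an improvement has to use straightness. Nivasch \cite{Niv} found configurations of chords that are impossible in a circle. One of his tools is that, along a concave chain of chords, rapidly spreading right endpoints force the left endpoints to cluster. Our planar argument uses a version of this effect for general convex curves.

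\paragraph{Higher dimensions.}
For fixed $d$, the zone of a hyperplane has complexity $O(n^{d-1})$ \cite{ESS}, and Aronov, Pellegrini and Sharir \cite{APS} proved the bound $O(n^{d-1}\log n)$ for convex surfaces. The constants in both results depend on $d$. Raz \cite{Raz} considered the \emph{outer} part of the zone, formed by the faces outside $K$. She bounded its complexity by $Adn^{d-1}$, with $A$ absolute, and left open whether the inner part is $O(n^{d-1})$ as well.

Theorem \ref{main} below bounds the two parts together by $d^{O(\log d)}3^d\binom{n}{d-1}$. Thus the best coefficient of $n^{d-1}$ is
\[
d^{O(\log d)}\frac{3^d}{(d-1)!}=\left(\frac{3e+o(1)}{d}\right)^{d},
\]
for the whole zone, for its outer part, and for the classical zone of a hyperplane. Moreover, a zone contains only a fraction $d^{O(\log d)}/n$ of the vertices of a simple arrangement, although each vertex is incident to $2^d$ cells. The remaining factor $d^{O(\log d)}$ is not determined here, and we do not know whether it can be made polynomial.

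The proof has three steps. We first prove a linear bound in the plane. We then transfer it, with a loss polynomial in $d$, to the faces of dimension two and three all of whose incident cells are in the zone; such faces are called \emph{popular} in \cite{APS}. Finally, we show that a typical vertex of the zone lies on a popular 3-face once the other hyperplanes are randomly sampled at rate $d^{-O(\log d)}$. This last step replaces the usual induction on $d$ by $O(\log d)$ rounds, each of which shrinks the dimension by a constant factor. The last two steps count dimensions in the algebra of Heaviside functions of Varchenko and Gelfand \cite{VG}, in the spirit of the linear-algebra proof of the Sauer--Shelah lemma \cite{FP}.

\section{The complexity of the zone}

Let $H$ be a set of $n$ hyperplanes in $\R^d$, let $K$ be convex, and let $\Z$ be the zone of $\sigma=\partial K$. An \emph{$i$-border} is a pair $(f,C)$, where $C\in\Z$ and $f$ is an $i$-face on the boundary of $C$. We write $\tau_i$ for the number of all $i$-borders, inner and outer, and $z(H)$ for the number of distinct vertices of the cells of $\Z$. From now on all implied constants are absolute, and logarithms are binary.

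We may assume that $H$ is in general position, since a small perturbation decreases none of these numbers (see \cite{APS,Raz}). Each cell of $\Z$ contains a point of $\overline K$ and a point outside $\overline K$. Replace $K$ by a generic smooth strictly convex body that contains the former points and avoids the latter. No cell leaves the zone, so we may assume that $K$ is such a body and that $\sigma$ is transversal to all the flats $F_I:=\bigcap_{h\in I}h$, for $I\subset H$.

\begin{thm}\label{main}
There is an absolute constant $A$ such that the following holds for all $d\ge2$ and $n\ge 2d$. For every set $H$ of $n$ hyperplanes and every convex set $K$ in $\R^d$,
\[
z(H)\le d^{A\log d}\binom{n}{d-1}
\quad\text{and}\quad
\tau_i\le d^{A\log d}\,2^{d-i}\binom di\binom{n}{d-1}\quad(0\le i<d).
\]
In particular, the complexity of $\Z$ is at most $d^{A\log d}\,3^d\binom{n}{d-1}$.
\end{thm}

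\begin{rem}
These bounds are tight up to a factor $d^{O(\log d)}$. Take $H$ in general position and $h\in H$. Let $K$ be a halfspace disjoint from $h$ whose boundary is very close to $h$. Every cell with a facet on $h$, on the side of $K$, is then in $\Z$. So the faces in $h$ alone, all of which are outer, give $\binom{n-1}{d-1}\ge\frac12\binom n{d-1}$ vertices and at least $2^{d-1-i}\binom{d-1}{i}\binom{n-1}{d-1}$ $i$-borders. The outer complexity is therefore at least $\frac16 3^d\binom n{d-1}$.
\end{rem}

The proof occupies the rest of the paper. For a finite set $G$ and $0<t\le1$, let $G_t$ be the random subset that contains each element independently with probability $t$. We will use the following standard decay estimate (cf.\ \cite{CF,CS}).

\begin{clm}\label{clm:decay}
Let $D,X\subset G$, with $|D|\le4$. Let $\mathcal P$ be a family of subsets of $G$ that contain $D$ and avoid $X$, such that $D\subset R'\subset R\in\mathcal P$ implies $R'\in\mathcal P$. Then
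$\Pr[G_t\in\mathcal P]\le16e^{-t|X|/2}\Pr[G_{t/2}\in\mathcal P]$.
\end{clm}
\begin{proof}
We have $\Pr[G_t\in\mathcal P]=t^{|D|}\Pr[G_t\cup D\in\mathcal P]$. Couple the samples so that $G_{t/2}\subset G_t$. If $G_t\cup D\in\mathcal P$, then $G_{t/2}\cup D\in\mathcal P$ and no element of $X$ is added in passing to $G_t$. Each is added with conditional probability at least $t/2$.
\end{proof}

\subsection{The planar case}

\begin{lem}\label{lem:plane}
For $d=2$ the zone has complexity $O(n)$.
\end{lem}

It suffices to count 1-borders. At most $4n$ of them have their edge outside $K$ \cite[Lemma 2]{Raz}, so we consider edges that meet the interior of $K$. Sending a generic tangent of $K$ to infinity turns $K$ into the epigraph of a smooth strictly convex function $\phi$. Put $\xi=\phi'$ and $\hat x=(x,\phi(x))$. A line that meets $K$ does so in a \emph{chord} $c$, with \emph{span} $[a_c,b_c]$ on the $x$-axis and slope $m_c$. Let $g_c(x)$ be the signed height of this line above $\hat x$.

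In each cell of the zone fix a point $\hat p$, and call $p$ its \emph{foot}. For each border of that cell choose a generic point $q$ of the edge inside $K$, and call $\hat pq$ its \emph{sight segment}. A sight segment meets only its own chord, and sight segments with different feet are disjoint. We denote the border by $(c,p)$.

Consider first borders $(c,p)$ with $b_c<p$. Suppose that $(e,p)$ is another one, with $a_e<a_c$. The path that follows $e$ from $\hat a_e$ and then the sight segment of $(e,p)$ lies above the line of $c$. It separates $c$, within $K$, from every $\hat p'$ with $p'>p$. So $p$ is the rightmost foot of a border on $c$. Hence, apart from one border per foot, there is at most one such border per chord, and there are $O(n)$ feet. The case $p<a_c$ is symmetric.

The remaining borders have $a_c<p<b_c$, and we call them \emph{incidences}. A \emph{system} is a set of incidences, with their sight segments, on given sets of chords and feet; we allow $\phi$ to be defined on any open interval. The numbers $a_c$, $b_c$, $p$, which are all distinct, are the \emph{marks}, and $N$ is their number. We must show that every system has $O(N)$ incidences. A system $S$ \emph{reduces} to $S'\subset S$, with the same marks, if $|S|=O(|S'|+N)$. The \emph{chain} of a foot is the set of chords incident to it.

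\begin{clm}\label{clm:basic}
Let $(c,p)$ be an incidence with sight segment $\hat pq$, and let $e\ne c$ be a chord.
\begin{enumerate}[(i)]
\item If the span of $e$ contains $p$, then $q$ lies below $e$, and $a_e<x(q)<b_e$.
\item If $a_c<a_e<p$, then $e$ has no incidence with foot in $(p,b_c)$.
\item If the spans of $k$ chords have a common point, we can delete at most $2k$ of their incidences so that every chain contains at most one of these chords.
\end{enumerate}
\end{clm}
\begin{proof}
Part (i) holds because the sight segment stays in $K$ and avoids $e$.

For (ii), let $\hat p'q'$ be the sight segment of such an incidence. By (i), $q$ is below $e$ and $q'$ is below $c$. Since $e$ starts below $c$, the chords cross, with $q'$ to the left of the crossing and $q$ to its right. So $\hat p,\hat p',q,q'$ appear in this cyclic order around the part of $K$ below both chords. The two sight segments then cross, a contradiction.

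For (iii), let $u$ be the common point. At each foot $p\le u$ keep, among the $k$ chords, only the incident one that starts first. By (ii), a chord deleted at $p$ has no incidence with foot in $(p,u]$, so it is deleted only once. Treat the feet $p>u$ symmetrically.
\end{proof}

By (i), no two spans in a chain are nested. We list a chain as $c_1,\dots,c_k$ so that, with the obvious abbreviations,
\[
a_1<\dots<a_k<p<b_1<\dots<b_k,\qquad m_1<\dots<m_k .
\]
For a continuous strictly increasing function $\theta$, put $|c|_\theta=\theta(b_c)-\theta(a_c)$. A system is \emph{$\theta$-expanding} if $|c_{i+1}|_\theta\ge40|c_i|_\theta$ throughout every chain, and \emph{$\theta$-contracting} if $|c_i|_\theta\ge40|c_{i+1}|_\theta$ throughout every chain.

\begin{clm}\label{clm:spread}
Every system reduces to one that is $\theta$-expanding or $\theta$-contracting.
\end{clm}
\begin{proof}
Group the chords by $s=\lfloor\log|c|_\theta\rfloor$ and by a chosen multiple of $2^s$ in $[\theta(a_c),\theta(b_c)]$. Apply Claim \ref{clm:basic}(iii) to each group. A chain now has at most four chords for each $s$. Keep one of them, and keep only the most frequent residue of $s$ modulo 7. Any two lengths in a chain then differ by a factor of at least 40. Since $|c_i|_\theta\le|c_{i-1}|_\theta+|c_{i+1}|_\theta$, the lengths first decrease and then increase. Keep all the decreasing parts or all the increasing parts.
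\end{proof}

We also measure lengths by counting. Let $\#[u,v]$ be the number of marks in $[u,v]$, and put $\|c\|=\#[a_c,b_c]$. The \emph{age} of $(c,p)$ is $\#[a_c,p]$, and its \emph{level} is the integer $j\ge1$ with $2^j\le\#[a_c,p]<2^{j+1}$. The incidence is \emph{early} if its age is at most $\#[p,b_c]$, in which case $\#[p,b_c]>\|c\|/2$. A system is \emph{forward} if
\begin{itemize}
\item every incidence $(c,p)$ is early and satisfies $\|c\|\ge(\#[a_c,p])^4$;
\item $\|c_{i+1}\|\ge\|c_i\|^4$ throughout every chain;
\item each chord has at most one incidence of each level.
\end{itemize}
Like expansion and contraction, this property passes to subsystems.

\begin{clm}\label{clm:forward}
Every system reduces to one that is forward, possibly after the reflection $x\mapsto-x$.
\end{clm}
\begin{proof}
Reflecting if necessary, we may assume that at least half of the incidences are early, and we keep only those. Put $L_s=2^{(3/2)^s}$ for $s\ge0$, and say that $c$ has class $s$ if $L_s\le\|c\|<L_{s+1}$. An incidence is \emph{crowded} if an earlier member of its chain has the same class. We show that $O(N)$ incidences are crowded.

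Fix $s$ with $L_s\le N$, and cut the marks into consecutive windows of $\lfloor L_s/2\rfloor$ marks. The foot of an early incidence of class $s$ lies in an earlier window than the right end of its chord. So, by Claim \ref{clm:basic}(ii), a chord of class $s$ has at most one crowded incidence per window. Set aside the one in the window of $a_c$. Sort the other crowded incidences $(c,p)$ of class $s$ into bins, by the window of $p$ and the window of $b_c$. There are $O\big((N/L_s)(L_{s+1}/L_s)\big)=O(N/\sqrt{L_s})$ bins.

In a bin, let $(c,p)$ have the smallest $a_c$. Any other member $(e,p')$ has $a_c<a_e<p$. By Claim \ref{clm:basic}(ii), $e$ has no incidence strictly between the two windows, so $(e,p')$ is its last crowded incidence. The number of crowded incidences is thus $O(N)+\sum_sO(N/\sqrt{L_s})=O(N)$.

Delete them, and keep the most frequent residue of the class modulo 5. Of any two lengths in a chain, one is now at least the fourth power of the other. Since $\|c_i\|<2\#[p,b_i]\le2\|c_{i+1}\|$, the lengths increase. For $i\ge2$, the age of $(c_i,p)$ is at most that of $(c_1,p)$, and hence at most $\#[p,b_1]\le\|c_i\|^{1/4}$. By Claim \ref{clm:basic}(ii), the next incidence of $c_i$ has its foot beyond $b_1$, so its age is at least twice as large. Deleting the first member of each chain gives a forward system.
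\end{proof}

The next claim turns contraction into expansion. It uses a heavy-path decomposition \cite{ST} of the dyadic intervals.

\begin{clm}\label{clm:pole}
A forward $\theta$-contracting system reduces to one in which every chord $c$ that has an incidence has a \emph{pole} $\zeta(c)>\theta(b_c)$, with the following properties.
\begin{enumerate}[(i)]
\item All members of a chain have the same pole $\zeta$. The chain is $\frac1{\zeta-\theta}$-expanding, and $\zeta-\theta(b_{i+1})\le\frac1{10}(\zeta-\theta(b_i))$.
\item If $(c,p)$ and $(e,p')$ have the same level, and both spans contain both feet, then $\zeta(c)=\zeta(e)$.
\end{enumerate}
\end{clm}
\begin{proof}
Identify each mark with its image under $\theta$, and write $|c|$ for $|c|_\theta$. In a randomly shifted dyadic grid, with probability at least $1/2$, the span of $c$ lies in a dyadic interval $I(c)$ of length in $(2|c|,4|c|]$. Fix a shift for which such chords carry at least half of the incidences, and keep only these. Delete the last member of each chain. Since $b_i-p\le|c_{i+1}|$, every incidence now satisfies $p-a_c\ge|c|/2$.

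Starting from $I(c)$, pass repeatedly to the half with more marks, taking the left half in case of a tie. Let $\zeta(c)$ be the limit point.

At most $N/4^j$ dyadic intervals have $4^j$ or more marks in each half. For each of them take the nine points that cut it into eighths, and let $Z_j$ be the set of all these points. Delete each incidence $(c,p)$ of level $j$ for which $[a_c,p]$ meets $Z_j$. Its mark $a_c$ is among the last $2^{j+1}$ marks up to a point of $Z_j$. So we delete at most $\sum_j9N4^{-j}2^{j+1}=O(N)$ incidences.

Let $(c,p)$ be a remaining incidence of level $j$. Let $e$ be a chord whose span contains $p$, with $\|e\|\ge4^j$ and $I(e)\subset I(c)$. We claim that $\zeta(e)=\zeta(c)$. Otherwise the descent from $I(c)$ turns away from $I(e)$ at some interval $I$, and both halves of $I$ have at least $4^j$ marks. As $p\in I$ and $p-a_c\ge|I|/8$, the interval $[a_c,p]$ meets $Z_j$, a contradiction. This proves (ii), and shows that the pole is constant on each chain.

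Now $|\zeta-p|\le4|c_{i+1}|\le|c_i|/10$. So, after we delete the last members once more, $\zeta(c)>a_c$ always holds. The chords with a given pole $\zeta\le b_c$ have the common point $\zeta$. By Claim \ref{clm:basic}(iii), all such chords together have $O(N)$ incidences, which we delete.

For the remaining chords, $0<\zeta-b_c<\zeta-a_c\le4|c|$. Their length with respect to $\frac1{\zeta-\theta}$ is therefore
\[
\frac{|c|}{(\zeta-a_c)(\zeta-b_c)}\in\left[\frac1{4(\zeta-b_c)},\frac1{\zeta-b_c}\right].
\]
Apply Claim \ref{clm:spread} with this function, separately to the chords and feet of each pole. The displayed bounds rule out contraction in a chain with two or more members, and they turn expansion into the last assertion of (i).
\end{proof}

Straightness of the chords is used in the following claim.

\begin{clm}\label{clm:core}
A forward $x$-expanding system has $O(N)$ incidences.
\end{clm}
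\begin{proof}
Write $|c|=b_c-a_c$. By Claims \ref{clm:spread} and \ref{clm:pole} we may assume that the system (a) is $\xi$-expanding, or (b) has poles as in Claim \ref{clm:pole}, for $\theta=\xi$.

\emph{Slopes.} The slope $m_c$ is the mean of $\xi$ over the span of $c$. In case (a), at least $39/40$ of the span of $c_{i+2}$ lies beyond $b_{i+1}$, so
\[
m_{i+2}-\xi(a_i)\ge\tfrac{39}{40}|c_{i+1}|_\xi\ge39|c_i|_\xi\ge39(m_i-\xi(a_i)).
\]
In case (b), split the integral of $\zeta-\xi$ over the span of $c_{i+2}$ at $b_i$ and $b_{i+1}$. Since $\zeta-\xi(b_i)\le\zeta-m_i$, we get
\[
(\zeta-m_{i+2})|c_{i+2}|\le(\zeta-m_i)\left(|c_i|+|c_{i+1}|+\tfrac1{10}|c_{i+2}|\right)\le\tfrac12(\zeta-m_i)|c_{i+2}|.
\]
Keep every second member of each chain. Then, whenever $f$ precedes $f'$ in a chain,
\begin{equation}\label{eq:slope}
m_{f'}-m_f\ge m_f-\xi(a_f)\ \text{ in case (a)},\qquad m_{f'}-m_f\ge\zeta-m_{f'}\ \text{ in case (b)}.
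\end{equation}

\emph{Heights.} Let $f$ precede $f'$ in the chain of $p$. Let $e$ be a chord with $a_{f'}\le a_e<p<b_e$, which in case (b) has the same pole. We claim that
\begin{equation}\label{eq:height}
g_f(y)\le2g_f(a_{f'})\qquad\text{for all }y\in[a_{f'},a_e].
\end{equation}
Let $\hat pq$ be the sight segment of $(f',p)$, and put $\ell=x(q)-a_{f'}$. By Claim \ref{clm:basic}(i), $x(q)>a_e$, and $q$ lies below $f$ and not above $e$. Thus $(m_{f'}-m_f)\ell\le g_f(a_{f'})$, and it suffices to show that
\[
g_f(y)-g_f(a_{f'})=\int_{a_{f'}}^y(m_f-\xi)\le(m_{f'}-m_f)\ell .
\]
In case (a) this is immediate from (\ref{eq:slope}). In case (b), the linear function $\lambda(x_1,x_2)=\zeta x_1-x_2$ increases along $e$, so $\lambda(\hat a_e)\le\lambda(q)$. The integral is then at most
\[
\int_{a_{f'}}^{a_e}(\zeta-\xi)=\lambda(\hat a_e)-\lambda(\hat a_{f'})\le\lambda(q)-\lambda(\hat a_{f'})=(\zeta-m_{f'})\ell,
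\]
and (\ref{eq:slope}) applies again.

\emph{Partners.} For each level $j$, cut the marks into windows of $2^{j-1}$ marks. Let $(f,p)$ have level $j$. Its \emph{partner} is the last chord $e$ that starts in the window of $a_f$ and has an incidence $(e,p')$ of level $j$. Both feet lie beyond this window and within $2^{j+1}$ marks of it, while $\|e\|,\|f\|\ge16^j$. So both spans contain both feet, and in case (b) the poles agree. Delete $(f,p)$ if $\#[a_f,a_e]\le2^{j/2}$. This removes $\sum_jO(N2^{-j/2})=O(N)$ incidences. The remaining ones keep the partners just defined.

\emph{A forbidden pattern.} To each chain $c_1,\dots,c_k$ with $k\ge5$ and foot $p$ assign the interval $I_p=[a_3,a_k]$. We claim that no two consecutive members $f,f'$ of a chain with foot $p'>p$ both start in $I_p$.

Suppose they do, and put $w=a_{f'}$. Claim \ref{clm:basic}(ii), applied to $c_3$ and $f'$, gives $p'>b_3$. So the age of $(f,p')$ is at least $\|c_3\|/2\ge\|c_2\|^4/2$. Its partner $e$ then satisfies $\#[a_f,a_e]>\|c_2\|^2/2\ge\|c_2\|$, whence $a_e>b_2$. By (\ref{eq:height}),
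\begin{equation}\label{eq:contra}
g_f(b_2)\le2g_f(w).
\end{equation}
On the other hand, let $u$ be the abscissa of $c_2\cap c_3$, and put $\Delta=m_3-m_2$. Claim \ref{clm:basic}(i), applied to $(c_3,p)$ and $(c_2,p)$, gives $a_k<u<b_1$. Using (\ref{eq:height}) for $c_2,c_3$ and $e=c_k$, we obtain
\[
g_{c_3}(w)\le g_{c_2}(w)\le2g_{c_2}(a_3)=2\Delta(u-a_3)\le2\Delta|c_1|,
\]
whereas $g_{c_3}(b_2)=\Delta(b_2-u)\ge39\Delta|c_1|$. Also $b_2-a_f\ge39|c_1|>2(w-a_f)$, and $m_f\ge m_3$ because $a_f\ge a_3$ and $b_f>b_3$. Since $g_{c_3}(a_f)\ge0$ and
\[
g_f(x)=g_{c_3}(x)-g_{c_3}(a_f)+(m_f-m_3)(x-a_f),
\]
we get $g_f(b_2)>2g_f(w)$, contradicting (\ref{eq:contra}).

\emph{Counting.} Consider $(c_i,p)$ with $4\le i\le k-1$. Charge it to the largest foot $p_0<p$ with $a_i\in I_{p_0}$, or to the chord $c_i$ if there is none. A chord is charged at most once, because $a_i\in I_p$. If $p_0$ is charged, the forbidden pattern gives $I_{p_0}\subset(a_{i-1},a_{i+1})\subset I_p$. So $p_0$ is charged neither by another member of this chain nor by a later chain. At most four members of each chain make no charge, and the claim follows.
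\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:plane}]
By Claims \ref{clm:forward}, \ref{clm:spread} and \ref{clm:core}, it suffices to treat a forward $x$-contracting system. Apply Claim \ref{clm:pole} with $\theta(x)=x$, and split the chords and feet according to their poles. This gives systems with disjoint sets of marks. The system with pole $\zeta$ lies in the halfplane $x<\zeta$, and it is both $x$-contracting and $\frac1{\zeta-x}$-expanding.

Apply Claim \ref{clm:forward} to this system, counting only its own marks. If the reflection is needed, the reflected system is forward and $x$-expanding, since reflection reverses the chains. Otherwise apply the projective map $(x,y)\mapsto\big(\frac1{\zeta-x},\frac y{\zeta-x}\big)$. It preserves segments, epigraphs of strictly convex functions and the order of the marks, so it too gives a forward $x$-expanding system. By Claim \ref{clm:core}, each system has size linear in its own number of marks. Summing over the poles completes the proof.
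\end{proof}

\subsection{Popular faces of dimension two and three}

From now on $d\ge3$. Put $\Phi=\sum_{l<d}\binom nl$, so that $\Phi\le d\binom n{d-1}$ for $n\ge2d$. Fix a generic linear function, called the \emph{height}. Each vertex is the lowest vertex of exactly $\binom di$ $i$-faces. The number of $i$-faces without a lowest vertex is therefore
\begin{equation}\label{eq:unb}
\binom n{d-i}\sum_{l<i}\binom{n-d+i}{l}\le\binom di\Phi .
\end{equation}

Next, for disjoint $I,R\subset H$ with $|I|\le d-2$, let $\beta(I,R)$ be the number of connected components of $(\sigma\cap F_I)\setminus\bigcup R$. Then
\begin{equation}\label{eq:comp}
\beta(I,R)\le2\sum_{l<d-|I|}\binom{|R|}l .
\end{equation}
Indeed, take the lowest point of the closure of a component, and let $I'\subset R$ consist of the hyperplanes through it. This point is one of the two critical points of the height on the sphere $\sigma\cap F_{I\cup I'}$. Near it, $I'$ cuts $\sigma\cap F_I$ into orthants, and by genericity it is a local minimum in only one of them. In particular, (\ref{eq:comp}) gives $|\Z|\le2\Phi$.

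A $j$-face is \emph{popular} if all its $2^{d-j}$ incident cells are in the zone. Let $U_{j,k}(H)$ be the number of pairs formed by a popular $j$-face and a $k$-face on its boundary.

\begin{prop}\label{prop:pop}
For all $n$ and all $d\ge3$, we have $U_{3,1}(H)\le d^{O(1)}\binom n{d-1}$.
\end{prop}

A popular 2-face need not meet $\sigma$, so Lemma \ref{lem:plane} does not apply to it directly. We therefore extend that lemma to cells that tend to reach the curve after sampling.

Let $L$ be a set of lines in general position, let $\gamma$ be the boundary of a compact convex set in the plane, transversal to the lines, and let $X$ be a finite set of points off the lines. For $R\subset L$, a cell of $\A(R)$ is \emph{occupied} if it meets $X$, and \emph{stray} if it is occupied and misses $\gamma$. Let $\mu(R)$ and $\nu(R)$ be the numbers of occupied and of stray cells. Both are nondecreasing in $R$. Let $\kappa(R)$ be the sum of the numbers of edges of the occupied cells.

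\begin{lem}\label{lem:robust}
If $\E\,\nu(L_t)\le Bt^{3/2}$ for all $0<t\le1$, then $\kappa(L)=O(|L|+B)$.
\end{lem}

For $J\subset H$ with $|J|=d-2$, we use these notions in the plane $F_J$. The lines are cut out by $H\setminus J$, the curve is $\sigma\cap F_J$, and $X$ has one point in each popular 2-face of $\A(H)$ in $F_J$. Let $\nu_J(R)$ be the number of stray cells for the lines cut out by $R\setminus J$.

\begin{lem}\label{lem:stray}
For all $0<t\le1$ we have $\sum_J\E\,\nu_J(H_t)=O(d^4t^2\Phi)$.
\end{lem}

We first deduce the proposition, and then prove the two lemmas.

\begin{proof}[Proof of Proposition \ref{prop:pop}]
By monotonicity, the hypothesis of Lemma \ref{lem:robust} holds in $F_J$ with $B_J=3\sum_{i\ge0}2^{3i/2}\,\E\,\nu_J(H_{2^{-i}})$. By Lemma \ref{lem:stray}, $\sum_JB_J=O(d^4\Phi)$. Hence, for $n\ge2d$,
\[
U_{2,1}(H)=O\left(n\binom n{d-2}+d^4\Phi\right)\le u\binom n{d-1},\qquad\text{where }u=\Theta(d^5).
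\]
For $n<2d$ the last bound follows by counting all the edges of $\A(H)$.

We now use one step of the recurrence of \cite{APS,ESS}. Take a pair $(f,e)$ counted by $U_{3,2}(H)$, and one of the $n-d+2$ hyperplanes $h$ that do not contain the 2-face $e$. Removing $h$ extends the pair to a pair $(f',e')$ counted by $U_{3,2}(H\setminus\{h\})$. At most two pairs have the same extension. If two do, then $(f'\cap h,e'\cap h)$ is counted by $U_{2,1}(H)$, and $h$ is one of the $d-2$ hyperplanes containing its 2-face. Thus
\[
(n-d+2)\,U_{3,2}(H)\le\sum_{h\in H}U_{3,2}(H\setminus\{h\})+(d-2)\,U_{2,1}(H).
\]
For $n=d-1$ we have $U_{3,2}\le4d^2$. Since $n\binom{n-1}{d-1}=(n-d+1)\binom n{d-1}$, induction gives $U_{3,2}(H)\le du\binom n{d-1}$ for $n\ge d-1$. Finally, $U_{3,1}\le3U_{3,2}$ by Euler's formula, and $U_{3,1}=0$ for $n<d-1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:robust}]
We may assume $X\ne\emptyset$. Letting $t\to0$ then shows that $\gamma\neq\emptyset$. Let $b(R)$ be the least number of lines whose removal from $R$ leaves no stray cell. We first prove that
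\begin{equation}\label{eq:b}
\E\,b(L_{2^{-j}})=O\big((|L|+B)2^{-5j/4}\big)\qquad(j\ge0).
\end{equation}

Fix a nonempty $R\subset L$. For points off the lines, let their distance be the number of lines of $R$ that separate them. Order $X$ so that each $x_i$ is a remaining point farthest from $\gamma\cup\{x_1,\dots,x_{i-1}\}$, and let $\delta_i$ be its distance from this set. Removing, for each $i$, the $\delta_i$ lines that separate $x_i$ from a nearest such point leaves no stray cell. Put $X_k=\{x_i:\delta_i\ge k\}$. Then
\[
b(R)\le\sum_{k=1,2,4,\dots}k|X_k|,\qquad |X_k|\le\nu(R).
\]
For $k\ge2^{12}$ we bound $|X_k|$ using the sample $R_t$ with $t=k^{-3/4}$, so that $tk\ge8$.

First we follow Haussler's packing argument \cite{Hau}. Give each edge of $\A(R_t)$ a weight, equal to the smaller of the numbers of points of $X_k$ in its two cells. The adjacency graph of the cells is planar and bipartite, so it has an orientation with outdegrees at most 2. The total weight is therefore at most $2|X_k|$.

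For $\ell\in R$, let $\psi_\ell$ be the weight that the edges on $\ell$ would get if $\ell$ were added to $R_t$, and put $\psi_\ell=0$ if $\ell\in R_t$. The expected total weight is at least $t\sum_\ell\E\psi_\ell$. If $\ell$ splits the $w$ points of $X_k$ in a cell into $w_1$ and $w_2$ points, then $\min(w_1,w_2)\ge w_1w_2/w$. Each pair of these points is separated by at least $k$ lines, so the cell contributes at least $k(w-1)/2$ to $\sum_\ell\psi_\ell$. If $M$ cells meet $X_k$, we conclude that $\frac{tk}2(|X_k|-\E M)\le2|X_k|$. Hence $|X_k|\le2\,\E M$.

Next we count those of the $M$ cells that are not stray. Each contains two points at distance at least $k$. Clip all cells to a fixed large generic triangle that contains $\gamma$ and $X$, and triangulate each from its lowest vertex $o$. The triangles containing the two points show that some vertex $o'$ of the cell is strictly separated from $o$ by at least $k/4$ lines of $R$. For fixed $o$, $o'$ and a fixed corner at $o$, consider the event that this is the lowest corner of a clipped cell that meets $\gamma$ and has $o'$ as a vertex. Claim \ref{clm:decay} applies to this event, with $D$ the lines through $o$ and $o'$. By Lemma \ref{lem:plane}, only $O(|R|)$ such events occur for any subset of $R$. Therefore
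\[
|X_k|\le2\,\E\,\nu(R_t)+O\big(|R|e^{-tk/8}\big)=2\,\E\,\nu(R_t)+O(|R|/k^2).
\]
Now let $R=L_{2^{-j}}$. Use the last bound for $k\ge k_0:=2^{12+j/4}$, and $|X_k|\le\nu(R)$ for smaller $k$. Summing over powers of two gives
\[
\E\,b(R)=O\Big(k_0B2^{-3j/2}+\sum_{k\ge k_0}\big(B2^{-3j/2}k^{-1/8}+|L|2^{-j}k^{-1}\big)\Big),
\]
which is (\ref{eq:b}).

We also need a form of the combination lemma of \cite{EGS}. For disjoint $G,G'\subset L$,
\begin{equation}\label{eq:comb}
\kappa(G\cup G')\le\kappa(G)+\kappa(G')+4\mu(G\cup G').
\end{equation}
To see this, insert the lines of $G'$ into $\A(G)$ one at a time. The count of edges on lines of $G$ grows only when a cell splits into two occupied cells, and then by at most 2. The same holds with $G$ and $G'$ exchanged.

Let $L=R^0\supset R^1\supset\cdots$, where each line of $R^j$ is kept in $R^{j+1}$ with probability $1/2$. Let $D^j\subset R^j$ attain $b(R^j)$, chosen as a function of $R^j$. Put $G^0=L$ and $G^{j+1}=G^j\cap D^j\cap R^{j+1}$. The set $G^j\setminus D^j$ has no stray cell, so $\kappa(G^j\setminus D^j)=O(|G^j|)$ by Lemma \ref{lem:plane}. The set $G^{j+1}$ and its complement in $G^j\cap D^j$ have the same distribution. Also $\mu(G^j)=O(|G^j|)+\nu(R^j)$ unless $G^j$ is empty, in which case $\kappa(G^j)=0$. Two applications of (\ref{eq:comb}) give
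\[
\E\,\kappa(G^j)\le2\,\E\,\kappa(G^{j+1})+O\big(\E|G^j|+\E\,\nu(R^j)\big).
\]
Since $|G^{j+1}|\le b(R^j)$, the error term is $O((|L|+B)2^{-5j/4})$ by (\ref{eq:b}). Moreover, $2^j\E\,\kappa(G^j)\le2^{j+1}|L|\,\E|G^j|\to0$. Multiplying by $2^j$ and summing proves the lemma.
\end{proof}

For $h\in H$, let $y_h$ be the indicator function of a fixed open side of $h$, and put $y_J=\prod_{h\in J}y_h$.

\begin{proof}[Proof of Lemma \ref{lem:stray}]
If a popular 2-face has a lowest vertex, then it bounds the cell with the same lowest vertex, and this cell is in $\Z$. By (\ref{eq:unb}) and $|\Z|\le2\Phi$, there are at most $3\binom d2\Phi$ popular 2-faces. This proves the lemma for $t>1/d$.

Fix $R\subset H$ and a cell $P$ of $\A(R)$, and put $S=\sigma\cap P$. Let $\mathcal J$ be the family of $(d-2)$-sets $J\subset H\setminus R$ for which $F_J\cap P$ is a stray cell. We claim that $|\mathcal J|$ is at most the total number of components of the sets $S\cap F_I$, over $I\subset H\setminus R$ with $|I|\le d-3$.

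Let $\pi=\sum_{J\in\mathcal J}c_Jy_J$ be a nonzero formal polynomial. The alternating sum of its values on the $2^{d-2}$ cells around a popular 2-face in $F_J\cap P$ is $\pm c_J$. These cells all meet $S$, so $\pi$ is nonzero at some point of $S$ off the hyperplanes.

For $x\in S$, let $\pi_x$ be the polynomial obtained by substituting $y_h(x)$ for every $y_h$ with $x\notin h$. Choose $I$ of maximum size such that $y_I$ has a nonzero coefficient in some $\pi_x$. Then $x\in F_I$ and $I\subset J$ for some $J\in\mathcal J$. As $F_J$ misses $S$, we have $|I|\le d-3$. When a point $x$ moves slightly within $S\cap F_I$, the polynomial $\pi_x$ changes only by the substitution of values for variables outside $I$. By the maximality of $I$, this does not change the coefficient of $y_I$. That coefficient is thus constant on each component of $S\cap F_I$.

Now fix one point $x$ in each component of each $S\cap F_I$, and map $\pi$ to the list of the corresponding coefficients of $y_I$ in $\pi_x$. We have just shown that this linear map is injective, which proves the claim. Summing over $P$ gives
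\[
\sum_{J\cap R=\emptyset}\nu_J(R)\le\sum_{I\subset H\setminus R,\ |I|\le d-3}\beta(I,R).
\]

A popular face meets $K$, because it meets the convex hull of any points of $\sigma$ chosen one from each incident cell. So a stray cell lies inside $K$ and is bounded, and the left side vanishes for $|R|<3$. For $|R|\ge3$ we have $1+|R|\le2\binom{|R|}2$. By (\ref{eq:comp}), the left side is therefore always at most six times the number of sets $Q\subset H$ with $|Q|<d$ and $|Q\cap R|\ge2$. For $R=H_t$, its expectation is at most $3d^2t^2\Phi$. The event $J\cap H_t=\emptyset$ is independent of $\nu_J(H_t)$, and has probability at least $1/e$ for $t\le1/d$. The lemma follows.
\end{proof}

\subsection{The vertices of the zone}

\begin{prop}\label{prop:vert}
For all $n$ and all $d\ge3$, we have $z(H)\le d^{O(\log d)}\binom n{d-1}$.
\end{prop}

We may assume $n\ge d$. Replace $H$ by a subset $H'$, of size at least $d$, that maximizes $z(H')/\binom{|H'|}{d-1}$, and write $z=z(H)$. Give the hyperplanes independent uniform labels in $[0,1]$, and let $H_t$ consist of those with label at most $t$. By maximality, $\E\,z(H_t)\le t^{d-1}z$.

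For a vertex $v$ of $\A(H)$, let $V$ denote the set of its $d$ hyperplanes, and let $P_t(v)$ be the cell of $\A(H_t\setminus V)$ that contains $v$. Then $v$ is a vertex of the zone in $\A(H_t)$ exactly when $V\subset H_t$ and $P_t(v)$ meets $\sigma$. These two events are independent, so
\begin{equation}\label{eq:vis}
\sum_v\Pr[P_t(v)\cap\sigma\ne\emptyset]\le z/t .
\end{equation}

A set of points \emph{shatters} $Y\subset H$ if it meets all the $2^{|Y|}$ open orthants of $Y$. For $i\le j$, call $v$ \emph{$(j,i,t)$-anchored} if there are disjoint $Y,J\subset V$, with $|Y|=d-j$ and $|J|=j-i$, and a set $W\subset\sigma\cap P_t(v)$ that shatters $Y$ and lies in a single open orthant of $J$. Thus, if the other $i$ hyperplanes of $V$ are removed and the hyperplanes outside $V$ are sampled at rate $t$, then $v$ lies on an $i$-face of a popular $j$-face. The property does not depend on the labels of $V$.

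Every vertex of the zone is $(d,d,1)$-anchored. The next lemma lowers $i$ and $j$ in turn. Call $v$ \emph{$s$-proper} if $|H_s\setminus V|\ge d$.

\begin{lem}\label{lem:step}
Let $3\le j\le d$, $1\le r<j$, $t\le1$ and $0<s\le t/2$. For each of the following two conditions, the expected number of $s$-proper vertices satisfying it is at most $d^{5j}(s/t)^rz/t$.
\begin{enumerate}[(a)]
\item The vertex is $(j,j,t)$-anchored but not $(j,r,s)$-anchored.
\item The vertex is $(j,r,t)$-anchored but not $(j',j',s)$-anchored, where $j':=\lfloor(j+3r)/2\rfloor$ is assumed to be less than $j$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal B$ be the set of those vertices in question that also satisfy $V\subset H_t\setminus H_s$. By independence, the expectation to be bounded is $(t-s)^{-d}\,\E|\mathcal B|$. If $\mathcal B$ is nonempty then $|H_s|\ge d$, and $P_s(v)$ is a cell of the zone in $\A(H_s)$ for each $v\in\mathcal B$. For every such $v$, fix sets $Y$, $J$, $W_v$ that show it is anchored at rate $t$.

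When $|H_s|\ge d$, define a \emph{trace} to be a pair $(Q,P)$, where $P$ is a cell of the zone in $\A(H_s)$, $Q\subset H_t\setminus H_s$, and $F_Q$ is a flat that meets $P$ and has dimension $q$ with $r<q\le j$. We will show that in both cases
\begin{equation}\label{eq:trace}
|\mathcal B|\le2(2d)^j\cdot(\text{number of traces}).
\end{equation}

This implies the lemma. Indeed, since $|H_s|\ge d$, the polyhedron $F_Q\cap\overline P$ has a vertex $u$. Its hyperplanes are those of $Q$ and $q$ members of $H_s$, and $P_s(u)\supset P$ meets $\sigma$. The trace is determined by $u$ and a side of each of these $q$ hyperplanes. So (\ref{eq:vis}) and (\ref{eq:trace}) give
\[
\frac{\E|\mathcal B|}{(t-s)^d}\le2(2d)^j\sum_{q=r+1}^j2^q\binom dq\Big(\frac s{t-s}\Big)^q\frac zs
\le4(8d^2)^j\Big(\frac st\Big)^r\frac zt\le d^{5j}\Big(\frac st\Big)^r\frac zt .
\]

\emph{Proof of (\ref{eq:trace}) in case (a).} Group the vertices of $\mathcal B$ by $Y$ and $P=P_s(v)$. In each group fix one vertex $v_0$, with hyperplanes $V_0$. Let $v$ be any vertex of the group. The set $W_{v_0}\subset\sigma\cap P$ shatters $Y$. It lies on one side of each hyperplane of $V\setminus V_0$, since these belong to $H_t\setminus V_0$. As $v$ is not $(j,r,s)$-anchored, we must have $|V\setminus V_0|<j-r$. Hence $(Y\cup(V\setminus V_0),P)$ is a trace. Given this trace, there are at most $d^j$ choices for $Y$. Each determines $v_0$, and leaves at most $2^j$ choices for $V\cap V_0$, which determines $v$.

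\emph{Proof of (\ref{eq:trace}) in case (b).} For $h\in V$, the \emph{upper side of $h$ at $v$} is the side containing the ascending ray from $v$ along the line $F_{V\setminus\{h\}}$. Put $k=\lceil(j-r)/2\rceil$, so that $j'=j-k+r$. Choose $J_v\subset J$ of size $k$ so that $W_v$ lies on the upper sides of all its members, or on the lower sides of all of them. Put $I=V\setminus(Y\cup J_v)$.

Group the vertices by $Y$, $I$, $P=P_s(v)$ and the choice of upper or lower. Consider one group, say an upper one. Its vertices lie in the $k$-flat $F=F_{Y\cup I}$. For each of them, let $\chi_v$ be the indicator function of the open cone in $F$ cut out by the upper sides of $J_v$. All points of this cone are higher than $v$. Pick a point $x_v$ of the cone very close to $v$, and let $X$ be the set of these points. Then $\chi_v(x_v)=1$, and $\chi_v(x_u)=0$ when $u$ is lower than $v$. So the functions $\chi_v$ are linearly independent on $X$.

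Each $\chi_v$ is a combination of the monomials $y_T$ with $T\subset J_v$. If $X$ does not shatter $T$, then the indicator of a missed orthant vanishes on $X$, and this expresses $y_T$ on $X$ through the monomials of proper subsets of $T$. Thus the size of the group is at most the number of sets $T$ that are shattered by $X$ and contained in some $J_v$.

Take such a $T\subset J_v$. For every $u$ in the group, $x_u$ and $W_u$ lie on the same side of each hyperplane of $H_t\setminus(Y\cup I)$, and $W_u$ shatters $Y$. So the set $\bigcup_uW_u\subset\sigma\cap P$ shatters $Y\cup T$. As $v$ is not $(j',j',s)$-anchored, $|T|<j-j'=k-r$. Hence $(Y\cup I\cup T,P)$ is a trace. A given trace arises in at most $2d^j2^j$ ways, counting the choices of the direction, of $Y$, and of the split of its other hyperplanes into $I$ and $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vert}]
Start with $j=d$ and $t=1$. While $j\ge4$, put $r=\max(1,\lfloor j/8\rfloor)$, apply part (a) and then part (b) of Lemma \ref{lem:step}, and replace $j$ by $j'$. Here $3\le j'\le4j/5$. When $j=3$, apply part (a) once, with $r=1$. In every application take
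\[
s=t\,(t\,d^{-7j})^{1/r},
\]
and then replace $t$ by $s$. As $r\ge j/16$,
\[
\log(1/s)\le(1+16/j)\log(1/t)+112\log d .
\]
The values of $j$ decrease geometrically. So there are $O(\log d)$ applications, and the product of the factors $1+16/j$ is bounded. The final rate, which we denote by $t$, therefore satisfies $2\le1/t\le d^{O(\log d)}$.

If $(n-d)t<8d$, the proposition follows from $z\le\binom nd\le n\binom n{d-1}$. Otherwise, by Chebyshev's inequality, each vertex is $t$-proper, and hence proper at all the earlier rates, with probability at least $3/4$. Each application loses at most $d^{-2j}z$ proper vertices in expectation, and these losses add up to less than $z/4$. So the expected number of $(3,1,t)$-anchored vertices is at least $z/2$.

For disjoint $Y,J\subset H$ with $|Y|=d-3$ and $|J|=2$, let $\mathcal E_t(Y,J)$ be the set of edges of $\A(H_t\cup Y\cup J)$ that lie on the line $F_{Y\cup J}$ and bound a popular 3-face of this arrangement in $F_Y$. Let $w(e)$ be the number of hyperplanes of $H$ that cross such an edge $e$. Suppose that $v$ is $(3,1,t)$-anchored by $Y$ and $J$. With conditional probability at least $1/2$, its remaining hyperplane is not in $H_t$, and then $v$ lies in an edge of $\mathcal E_t(Y,J)$.

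Apply Claim \ref{clm:decay} to each event $e\in\mathcal E_t(Y,J)$, with $D$ the at most two hyperplanes that cut off $e$. Since $w\exp(-tw/2)\le1/t$, we obtain
\[
\frac z4\le\sum_{Y,J}\E\sum_{e\in\mathcal E_t(Y,J)}w(e)
\le\frac{16}t\sum_{Y,J}\E|\mathcal E_{t/2}(Y,J)|
\le\frac{16}t\cdot\frac{\E\,U_{3,1}(H_{t/2})}{(t/2)^{d-1}} .
\]
By Proposition \ref{prop:pop} and $\E\binom{|H_{t/2}|}{d-1}=(t/2)^{d-1}\binom n{d-1}$, the right side is at most $d^{O(1)}t^{-1}\binom n{d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $d=2$ is Lemma \ref{lem:plane}. For $d\ge3$, Proposition \ref{prop:vert} bounds $z(H)$. If an $i$-face of a cell of $\Z$ has a lowest vertex, this vertex is counted by $z(H)$. Each $i$-face bounds $2^{d-i}$ cells, so (\ref{eq:unb}) gives
\[
\tau_i\le2^{d-i}\binom di\big(z(H)+\Phi\big).
\]
The theorem follows, since $\Phi\le d\binom n{d-1}$ and $\sum_i2^{d-i}\binom di\le3^d$.
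\end{proof}

We conclude by extending the bound on vertices to neighborhoods of the surface, by the method of \cite{CS}. Suppose that a vertex is strictly separated from a point of $\partial K\setminus\bigcup H$ by at most $k$ hyperplanes. For $t=1/(k+1)$, it is a vertex of the zone in $\A(H_t)$ with probability at least $t^d/e$. On the other hand, $\E\,z(H_t)\le d^{O(\log d)}t^{d-1}\binom n{d-1}$, by Lemma \ref{lem:plane} and Proposition \ref{prop:vert}. This proves the following.

\begin{thm}
Let $H$ be a set of $n$ hyperplanes in general position in $\R^d$, $d\ge2$, let $K$ be convex, and let $k\ge0$. At most $d^{O(\log d)}(k+1)\binom n{d-1}$ vertices of $\A(H)$ are strictly separated from some point of $\partial K\setminus\bigcup H$ by $k$ or fewer hyperplanes.
\end{thm}

\end{document}
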